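\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{organization*}{Organization}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Gr}{\operatorname{Gram}}
\renewcommand{\epsilon}{\varepsilon}

\title[Products and quotients]{Tensorization of Sobolev spaces and rigidity of Gaussian quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Sobolev space, tensorization, pyramid, Lipschitz order}

\begin{document}

\begin{abstract}
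We solve the tensorization problem for Sobolev spaces on metric measure spaces, for every exponent $p\in[1,\infty]$ and without geometric assumptions on the factors. We also treat countable products and functions of bounded variation. One step of the proof resembles the principle by which monotone lower semicontinuous invariants extend to Gromov's pyramids. In addition, we determine all inclusions between quotients of the Gaussian pyramid by compact linear groups.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper concerns products and quotients of metric measure spaces. We begin with some background.

A \emph{pm-space} is a complete separable metric space with a Borel probability measure. We write $Y\prec X$ if a $1$-Lipschitz map pushes the measure of $X$ to that of $Y$. A \emph{pyramid} is a non-empty family of pm-spaces which is directed and downward-closed for $\prec$, and closed in the box topology (see \cite{S}).

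Esaki, Kazukawa and Mitsuishi \cite[Section 3]{EKM} built a theory of invariants of pyramids on the following principle: \emph{a monotone lower semicontinuous quantity is continuous along approximations from below}. They used it to compute Poincar\'e constants of infinite products of smooth spaces. A similar statement holds for energies of functions. There, strict convexity turns the convergence of a number into the convergence of functions. We answer two questions, of which the first is our main concern.

\begin{question}\label{q}
Is the Sobolev space of a product determined by the Sobolev spaces of the factors? What does a quotient of the Gaussian pyramid remember about the group?
\end{question}

The first question is known as the \emph{tensorization problem}. Fix $p\in[1,\infty]$. Let $W^{1,p}(X)$ be the Sobolev space and $|Du|$ the minimal weak upper gradient. Fix a norm on $\R^2$ with $\|(a,b)\|=\|(|a|,|b|)\|$ and $\|(1,0)\|=\|(0,1)\|=1$, and let $\|\cdot\|_*$ be its dual. We equip $Z=X\times Y$ with the distance $\|(d_X,d_Y)\|$ and the product measure.

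We say that $f\in L^p(Z)$ \emph{has a partial gradient in $X$} if, for some $g\in L^p(Z)$ and almost every $y$, we have $f(\cdot,y)\in W^{1,p}(X)$ and $|Df(\cdot,y)|\le g(\cdot,y)$. We then put $|D_Xf|(x,y):=|Df(\cdot,y)|(x)$. The same terminology is used for $Y$.

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be pm-spaces and $p\in[1,\infty]$. A function $f\in L^p(X\times Y)$ belongs to $W^{1,p}(X\times Y)$ if and only if it has partial gradients in $X$ and in $Y$. In this case,
\[
|Df|=\big\|(|D_Xf|,|D_Yf|)\big\|_*\quad\text{almost everywhere.}
\]
\end{theorem}

The problem goes back to Ambrosio, Gigli and Savar\'e \cite{AGS2}, who treated $p=2$ under lower Ricci curvature bounds. Further cases are due to Ambrosio, Pinamonti and Speight \cite{APS}, and to Gigli and Han \cite{GH} when one factor is an interval.

The strongest earlier results that we know are those of Eriksson-Bique, Rajala and Soultanis \cite{ERS1,ERS2}. They cover the case where one factor is doubling and supports a Poincar\'e inequality, and the case where $p=2$ and the factors are infinitesimally quasi-Hilbertian. For $1<p<\infty$ they also obtained the inequality $\ge$ in general, with equality for finite sums $\sum u_i(x)v_i(y)$, and they asked whether such sums are dense. We show that these sums are always dense in energy (Proposition \ref{prop:approx}), but not always in norm (Example \ref{ex:norm}).

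The difficulty is to regularize $f$ in $x$ without increasing its gradient in $y$. The resolvent of the energy of $X$ is nonlinear, so we cannot move $|D_Y|$ through it. We evaluate the resolvent only on a lattice of step functions and interpolate on simplices. On each simplex the linear part of the interpolation is a doubly stochastic kernel, so it does not increase the energy in $y$. This gives an approximation of $f$ from below.

The proof allows infinite distances (Subsection \ref{sub:sob}). Such extended spaces represent pyramids \cite{GSV}, and they include infinite products.

\begin{theorem}\label{thm:countable}
Let $Z$ be the product of countably many pm-spaces $X_i$ with the $\ell_q$-distance, where $q\in[1,\infty]$, and let $q'$ be the conjugate exponent. Then $f\in L^p(Z)$ belongs to $W^{1,p}(Z)$ if and only if it has a partial gradient in every $X_i$ and $\|(|D_{X_i}f|)_i\|_{q'}\in L^p(Z)$. In this case, this function equals $|Df|$.
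\end{theorem}

For $u\in L^1(X)$, let $\TV(u)$ be the infimum of $\liminf_k\int|Du_k|$ over all sequences $u_k\in W^{1,1}(X)$ converging to $u$ in $L^1$. This is the usual total variation (see \cite{AD}).

\begin{theorem}\label{thm:bv}
For the $\ell_\infty$-product of two pm-spaces and every $f\in L^1(X\times Y)$,
\[
\TV(f)=\int_Y\TV(f(\cdot,y))\,dm_Y+\int_X\TV(f(x,\cdot))\,dm_X .
\]
\end{theorem}

We turn to the second question. Let $V\ne0$ be a finite-dimensional Euclidean space and $G\subset O(V)$ a compact group. We give $V^n$ the standard Gaussian measure and the diagonal action. Let $P(G,V)$ be the smallest pyramid containing all the spaces $V^n/G$. Limits of Grassmann and flag manifolds are of this form \cite{ST}. If the space $V^G$ of fixed vectors is non-zero, then projecting onto it shows that $P(G,V)$ is the Gaussian pyramid $\Gamma^\infty$.

It was noted in \cite{EKM} that such limits had not been distinguished from $\Gamma^\infty$. Shioya and Yokota \cite{SY} recently solved Fukaya's problem by distinguishing $\Gamma^\infty$ and its two Hopf quotients up to scaling. In particular, they proved $P(U(1),\mathbb C)\subsetneq P(O(1),\R)$, and they proposed the study of other quotients. We determine the whole order relation.

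\begin{theorem}\label{thm:quot}
Let $G\subset O(V)$ and $H\subset O(W)$ be compact, with $V^G=0$. Then $P(H,W)\subset P(G,V)$ if and only if there is a continuous homomorphism $G\to H$ which makes $W$ isomorphic to a $G$-submodule of some $V^n$.
\end{theorem}

\begin{corollary}\label{cor:quot}
Suppose that $V^G=0$ and $W^H=0$.
\begin{enumerate}
\item If $tP(H,W)=P(G,V)$, where $t>0$ rescales distances, then $t=1$.
\item If $V$ and $W$ are irreducible, then $P(H,W)=P(G,V)$ if and only if a linear isometry of $V$ onto $W$ conjugates $G$ to $H$.
\item Two pyramids of the form $P(\prod_iO(d_i),\bigoplus_i\R^{d_i})$ coincide if and only if the two lists of integers $d_i$ generate the same additive semigroup.
\end{enumerate}
\end{corollary}

\begin{organization*}
Section \ref{sec:pre} collects basic facts on Sobolev functions. Section \ref{sec:grad} proves the lower bound for $|Df|$, and the upper bound for finite sums of products. Theorem \ref{thm:main} is proved in Section \ref{sec:approx}, and Theorems \ref{thm:countable} and \ref{thm:bv} in Section \ref{sec:appl}. Section \ref{sec:quot}, which can be read separately, treats Gaussian quotients.
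\end{organization*}

\section{Preliminaries}\label{sec:pre}

\subsection{Sobolev functions}\label{sub:sob}
In Sections \ref{sec:pre}--\ref{sec:appl}, $X$ and $Y$ are Polish spaces with Borel probability measures. Each has a distance with values in $[0,\infty]$, and convergence in this distance implies convergence in the topology. This class contains all pm-spaces and is closed under countable $\ell_q$-products. Our general reference is \cite{HKST}.

A \emph{curve} is a non-constant rectifiable path on a compact interval, parametrized by arc length. A family of curves is \emph{exceptional} if some Borel function $\rho:X\to[0,\infty]$ in $L^p$ has infinite integral along each of them. A property holds for \emph{almost every curve} if it fails only on an exceptional family. Countable unions of exceptional families are exceptional. Almost every curve has zero length in a given null set.

A Borel function $g\ge0$ in $L^p$ is a \emph{weak upper gradient} of a Borel function $u:X\to\R$ if, for almost every curve $\gamma$, the function $u\circ\gamma$ is absolutely continuous and $|(u\circ\gamma)'|\le g\circ\gamma$ a.e. If $\rho$ corresponds to the remaining curves and $\epsilon>0$, then $G=g+\epsilon\rho$ is an \emph{upper gradient}. This means that the increment of $u$ along every curve $\gamma$ is at most $\int_\gamma G$.

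The space $W^{1,p}(X)$ consists of the classes in $L^p$ with a representative that has a weak upper gradient. Two such representatives agree along almost every curve. Weak upper gradients are stable under countable infima and changes on null sets, so there is an a.e.\ smallest one, $|Du|$. For pm-spaces and $1<p<\infty$, these notions agree with those defined by relaxation or by test plans \cite{AGS1}.

One-variable calculus along curves gives the following facts. The map $u\mapsto|Du|$ is subadditive and absolutely homogeneous. Lipschitz functions of finitely many Sobolev functions are Sobolev. Finally, gradients are \emph{local}: $|Du|=|Dv|$ a.e.\ on $\{u=v\}$.

We say that $g_k$ \emph{$p$-converges} to $g$ if $g_k\to g$ in $L^p$ when $p<\infty$, and if $g_k\to g$ in $L^1$ with $\sup_k\|g_k\|_\infty<\infty$ when $p=\infty$. If a sequence $p$-converges on $X\times Y$, then along a subsequence almost all of its slices $p$-converge.

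\begin{lemma}\label{lem:closure}
Let $u_k\in W^{1,p}(X)$ converge in measure to $u\in L^p$. If $|Du_k|\le g_k$ and $g_k$ $p$-converges to $g$, then $u\in W^{1,p}(X)$ and $|Du|\le g$.
\end{lemma}
\begin{proof}
Passing to a subsequence, we may assume that both sequences converge a.e.\ and that $\sup_kg_k\in L^p$. Along almost every curve, the functions $u_k$ are equicontinuous and converge a.e., hence uniformly. Represent $u$ by $\lim_k u_k$ where this limit exists in $\R$, and by $0$ elsewhere. By dominated convergence, $g$ is a weak upper gradient of this representative.
\end{proof}

\subsection{Energies}
To treat all exponents together, we call $\varphi:[0,\infty)\to[0,\infty]$ a \emph{gauge} in the following cases:
\begin{itemize}
\item $1<p<\infty$ and $\varphi(t)=t^p$;
\item $p=1$ and $\varphi$ is finite, strictly convex and superlinear, with $\varphi(0)=0$;
\item $p=\infty$, $\varphi(t)=t^2$ on some interval $[0,M]$, and $\varphi=\infty$ beyond it.
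\end{itemize}
Given finitely many $g_i\ge0$ in $L^p$, there is a gauge with $\varphi(g_i)\in L^1$ for all $i$. For $p=1$ this is the theorem of de la Vall\'ee Poussin.

\begin{lemma}\label{lem:gauge}
Let $g_k\ge0$ and $\sup_k\int\varphi(g_k)<\infty$. Then a subsequence converges weakly in $L^1$ to some $g$, and along it the following hold.
\begin{enumerate}
\item Suitable convex combinations of the tails $p$-converge to $g$.
\item $\int w\varphi(g)\le\liminf_k\int w\varphi(g_k)$ for every bounded $w\ge0$.
\item If $\limsup_k\int\varphi(g_k)\le\int\varphi(g)$, then $g_k$ $p$-converges to $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sequence is uniformly integrable and bounded in $L^p$. Weak compactness, Mazur's lemma and Fatou's lemma give everything except (3). For (3), apply (2) to $(g_k+g)/2$. It follows that the non-negative functions
\[
\tfrac12\varphi(g_k)+\tfrac12\varphi(g)-\varphi\big(\tfrac12(g_k+g)\big)
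\]
tend to $0$ in $L^1$. By strict convexity $g_k\to g$ in measure, and hence in $L^1$. If $1<p<\infty$, the $L^p$-norms converge as well, so $g_k\to g$ in $L^p$.
\end{proof}

We put $\E_\varphi(u):=\int\varphi(|Du|)\,dm_X$ on $W^{1,p}(X)$, and $\E_\varphi:=\infty$ on the rest of $L^p(X)$. By Lemmas \ref{lem:closure} and \ref{lem:gauge}, $\E_\varphi$ is lower semicontinuous for $L^1$-convergence. The same is true if a weight $w$ with $1\le w\le2$ is inserted in the integral.

\subsection{Partial gradients}
Fix a refining sequence $\mathcal A_k$ of finite Borel partitions of $X$ which generates the Borel sets. We ignore null cells. For $m_X(A)>0$ we write $f_A(y):=m_X(A)^{-1}\int_Af(x,y)\,dm_X(x)$.

\begin{lemma}
If $f$ has a partial gradient in $X$, then $|D_Xf|$ can be chosen Borel on $Z$.
\end{lemma}
\begin{proof}
Choose a gauge such that $\varphi(g)\in L^1(Z)$ for the majorant $g$. The map $y\mapsto f(\cdot,y)\in L^1(X)$ is measurable. Lower semicontinuity for the weights $1$ and $1+1_A$ shows that $y\mapsto\int_A\varphi(|Df(\cdot,y)|)\,dm_X$ is measurable. Hence the averages of $\varphi(|Df(\cdot,y)|)$ over the cells of $\mathcal A_k$ are jointly measurable. We conclude by martingale convergence for each fixed $y$.
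\end{proof}

\begin{lemma}\label{lem:average}
If $f$ has a partial gradient in $Y$, then $f_A\in W^{1,p}(Y)$ and $|Df_A|\le|D_Yf|_A$.
\end{lemma}
\begin{proof}
Take independent samples $x_i$ from the normalized restriction of $m_X$ to $A$. We use the strong law of large numbers in $L^p(Y)$, or in $L^1(Y)$ if $p=\infty$. Almost surely, the empirical means of $f(x_i,\cdot)$ and $|D_Yf|(x_i,\cdot)$ $p$-converge to $f_A$ and $|D_Yf|_A$. Now Lemma \ref{lem:closure} applies.
\end{proof}

The next lemma resembles the principle of \cite{EKM}.

\begin{lemma}\label{lem:principle}
Suppose that $f_k$ and $f$ have partial gradients in $X$ of finite $\varphi$-energy, that $f_k\to f$ in $L^1(Z)$, and that
\[
\limsup_{k\to\infty}\int_Z\varphi(|D_Xf_k|)\le\int_Z\varphi(|D_Xf|).
\]
Then $|D_Xf_k|$ $p$-converges to $|D_Xf|$.
\end{lemma}
\begin{proof}
Let $g$ be the weak limit of a subsequence of $|D_Xf_k|$. Take convex combinations as in Lemma \ref{lem:gauge}(1) and apply Lemma \ref{lem:closure} on slices. This gives $|D_Xf|\le g$. Lemma \ref{lem:gauge}(2) gives $\int\varphi(g)\le\int\varphi(|D_Xf|)$. Since $\varphi$ is strictly increasing where finite, $g=|D_Xf|$. Lemma \ref{lem:gauge}(3) finishes the proof.
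\end{proof}

\section{Gradients on products}\label{sec:grad}

For $1<p<\infty$, the results of this section are essentially contained in \cite{ERS2}. We give proofs which cover all exponents.

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
Every $f\in W^{1,p}(Z)$ has both partial gradients, and $\|(|D_Xf|,|D_Yf|)\|_*\le|Df|$.
\end{proposition}
\begin{proof}
Let $G=|Df|+\epsilon\rho$ be an upper gradient of a Borel representative of $f$. Restricting to slices shows that both partial gradients exist and are at most $G$. By truncation and locality, we may assume that $f$ is bounded. Fix $a,b>0$ with $\|(a,b)\|=1$, so that $a,b\le1$. It suffices to prove
\begin{equation}\label{eq:ab}
a|D_Xf|+b|D_Yf|\le G\quad\text{a.e.}
\end{equation}

Let $\beta$ be a curve in $Y$ and $I=[t_0,t_1]$ an interval in its domain. Let $f_I(x)$ and $G_I(x)$ be the averages of $f(x,\beta_t)$ and $G(x,\beta_t)$ over $t\in I$. Put
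\[
q_I(x):=|f(x,\beta_{t_1})-f(x,\beta_{t_0})|/|I|\le G_I(x).
\]
We claim that $(G_I-bq_I)/a$ is an upper gradient of $f_I$.

As $q_I$ is bounded, we need only consider curves $\alpha:[0,\ell]\to X$ with $\int_\alpha G_I<\infty$. Put $h(s,t)=f(\alpha_s,\beta_t)$. Lines with velocity $(1,0)$, $(0,1)$ or $(a,\pm b)$ are mapped by $(\alpha,\beta)$ to $1$-Lipschitz paths in $Z$. So $h$ is absolutely continuous on almost every such line, with derivative bounded by $G(\alpha_s,\beta_t)$. Thus $h$ is a $W^{1,1}$-function on the rectangle, and $a|\partial_sh|+b|\partial_th|\le G(\alpha_s,\beta_t)$ a.e. Integration gives
\[
a|f_I(\alpha_\ell)-f_I(\alpha_0)|+b\int_\alpha q_I\le\int_\alpha G_I ,
\]
which is the claim.

For almost every $\beta$, the function $\|G(\cdot,y)\|_p$ is integrable along $\beta$. If $p=\infty$, it is also at most $\|G\|_\infty$ a.e.\ along $\beta$. We may further assume that $\beta$ has zero length in the null set of $y$ where $|D_Xf|(\cdot,y)$ does not represent $|Df(\cdot,y)|$. Then $t\mapsto f(x,\beta_t)$ is absolutely continuous for a.e.\ $x$, with derivative bounded by $G(x,\beta_t)$.

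Now shrink $I$ to a point $t$. By the vector-valued Lebesgue differentiation theorem, for a.e.\ $t$ the functions $f_I$, $G_I$ and $q_I$ $p$-converge to $f(\cdot,\beta_t)$, $G(\cdot,\beta_t)$ and $|\partial_tf(\cdot,\beta_t)|$. Lemma \ref{lem:closure} gives
\[
b\,|\partial_tf(x,\beta_t)|\le L(x,\beta_t)\quad\text{for a.e. }(x,t),\qquad L:=(G-a|D_Xf|)_+ .
\]
Integrating over $x\in A$, we see that $L_A/b$ is a weak upper gradient of $f_A$. Let $A$ be the cell of $\mathcal A_k$ containing $x$, and let $k\to\infty$. Martingale convergence and Lemma \ref{lem:closure} give $b|Df(x,\cdot)|\le L(x,\cdot)$ for a.e.\ $x$. Since $a|D_Xf|\le G$, this is \eqref{eq:ab}.
\end{proof}

\subsection{Finite tensors}
A \emph{finite tensor} is a function $F(x,y)=\sum_{i=1}^Mu_i(x)v_i(y)$ with bounded $u_i\in W^{1,p}(X)$ and bounded $v_i\in W^{1,p}(Y)$.

\begin{proposition}\label{prop:tensor}
A finite tensor $F$ belongs to $W^{1,p}(Z)$, and $|DF|\le\|(|D_XF|,|D_YF|)\|_*$.
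\end{proposition}
\begin{proof}
Write $u=(u_i)$ and $v=(v_i)$, using bounded representatives with weak upper gradients. For $c\in\mathbb Q^M$, put $N_x(c):=|D(c\cdot u)|(x)$. Outside a null set, on which we put $N_x=0$, this extends to a seminorm on $\R^M$. By subadditivity, $N_x(c)=|D(c\cdot u)|(x)$ a.e.\ for each real $c$. Define $N'_y$ from $v$ in the same way. Then
\[
|D_XF|(x,y)=N_x(v(y)),\qquad|D_YF|(x,y)=N'_y(u(x)).
\]
For almost every curve $\alpha$ and a.e.\ $t$, we have
\begin{equation}\label{eq:allc}
|c\cdot(u\circ\alpha)'(t)|\le N_{\alpha_t}(c)\,|\dot\alpha_t|\quad\text{for all }c\in\R^M,
\end{equation}
because it is enough to check rational $c$. Here $|\dot\alpha_t|$ is the metric speed. Both \eqref{eq:allc} and absolute continuity persist under non-decreasing Lipschitz reparametrizations.

A function in $L^p(X)$ is also in $L^p(Z)$. Hence the curves in $Z$ whose projections, parametrized by arc length, lie in a given exceptional family form an exceptional family. So for almost every curve $\gamma=(\alpha,\beta)$, the function $F\circ\gamma$ is absolutely continuous and
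\[
|(F\circ\gamma)'|\le N_{\alpha_t}(v(\beta_t))\,|\dot\alpha_t|+N'_{\beta_t}(u(\alpha_t))\,|\dot\beta_t| .
\]
Since $\|(|\dot\alpha_t|,|\dot\beta_t|)\|=1$ a.e., the assertion follows.
\end{proof}

\section{Approximation from below}\label{sec:approx}

\subsection{Resolvents}
Let $\E:L^\infty(X)\to[0,\infty]$ be convex and lower semicontinuous for $L^2$-convergence. Assume that $\E(0)=0$, that $\E$ is unchanged by adding constants, and that
\begin{equation}\label{eq:submod}
\E(u\wedge v)+\E(u\vee v)\le\E(u)+\E(v).
\end{equation}
By locality, $\E_\varphi$ is such a functional. So is $\TV$, by passing to the limit.

Fix $\lambda>0$. For $h\in L^\infty(X)$, let $Rh$ be the minimizer of
\[
u\longmapsto\E(u)+\lambda\|u-h\|_2^2 .
\]
Taking $v$ constant in \eqref{eq:submod} shows that truncation does not increase $\E$. So we may minimize over $\{|u|\le\|h\|_\infty\}$. A minimizer exists by weak compactness, and it is unique by strict convexity. The following lemma is standard for nonlinear Dirichlet forms (see \cite{CG}).

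\begin{lemma}\label{lem:resolvent}
We have $R(h+c)=Rh+c$ for constants $c$, and $\int Rh=\int h$. If $h\le h'$, then $Rh\le Rh'$.
\end{lemma}
\begin{proof}
The first two statements hold because adding a constant does not change $\E$. Let $u=Rh$ and $u'=Rh'$. Replacing $(u,u')$ by $(u\wedge u',u\vee u')$ changes $(u-h)^2+(u'-h')^2$ by $-2(u-u')_+(h'-h)\le0$. By \eqref{eq:submod}, the new pair also consists of minimizers. Uniqueness gives $u=u\wedge u'$.
\end{proof}

\subsection{Interpolation}\label{sub:interp}
Fix $\delta\in(0,1]$ and a partition $A_1,\dots,A_N$ of $X$ into sets of positive measure. For $a\in\R^N$, write $\widehat a:=\sum_ja_j1_{A_j}$. For $b\in\delta\mathbb Z^N$, put $U_b:=R\,\widehat b$.

We round all coordinates of $a$ with one common threshold. Let $\theta_b(a)$ be the Lebesgue measure of
\[
\{\tau\in[0,1)\mid\delta\lfloor a_j/\delta+\tau\rfloor=b_j\text{ for all }j\}.
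\]
The functions $\theta_b$ are Lipschitz, their sum is $1$, and $\theta_b(a)=0$ unless $\|a-b\|_\infty<\delta$. We define
\[
S(a):=\sum_b\theta_b(a)\,U_b .
\]
This is the piecewise affine interpolation on the Freudenthal--Kuhn triangulation, familiar from the Lov\'asz extension \cite{L}. Its simplices are
\[
\Delta=\{b+\delta t\mid1\ge t_{\sigma(1)}\ge\dots\ge t_{\sigma(N)}\ge0\},
\]
where $b\in\delta\mathbb Z^N$ and $\sigma$ is a permutation.

\begin{lemma}\label{lem:interp}
\begin{enumerate}
\item On each simplex $\Delta$ the map $S$ is affine. Its partial derivatives $k^\Delta_j=\partial S/\partial a_j\in L^\infty(X)$ satisfy
\[
k_j^\Delta\ge0,\qquad\sum_jk_j^\Delta=1,\qquad\int_Xk_j^\Delta\,dm_X=m_X(A_j).
\]
\item Let $u\in L^\infty(X)$, $a\in\R^N$ and $\eta:=\delta+\|\widehat a-u\|_2$. Then
\[
\sum_b\theta_b(a)\E(U_b)\le\E(u)+\lambda\eta^2,\qquad\|S(a)-u\|_2^2\le\frac2\lambda\E(u)+4\eta^2 .
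\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $b^i:=b+\delta(e_{\sigma(1)}+\dots+e_{\sigma(i)})$, $0\le i\le N$, be the vertices of $\Delta$. In the interior of $\Delta$, the $j$-th coordinate is rounded up exactly when $\tau\ge1-t_j$. Hence
\[
S(b+\delta t)=U_{b^0}+\sum_{i=1}^Nt_{\sigma(i)}\,(U_{b^i}-U_{b^{i-1}}),
\]
and by continuity this holds on all of $\Delta$. So $k^\Delta_{\sigma(i)}=(U_{b^i}-U_{b^{i-1}})/\delta$. By Lemma \ref{lem:resolvent}, this function is non-negative and has integral $m_X(A_{\sigma(i)})$. The sum over $i$ is $(U_{b^N}-U_{b^0})/\delta$. It equals $1$ because $\widehat{b^N}=\widehat{b^0}+\delta$.

(2) If $\theta_b(a)>0$, then $\|\widehat b-u\|_2\le\eta$. Comparing the minimizer $U_b$ with $u$ gives
\[
\E(U_b)+\lambda\|U_b-\widehat b\|_2^2\le\E(u)+\lambda\eta^2 .
\]
In particular $\|U_b-u\|_2^2\le2\E(u)/\lambda+4\eta^2$. Averaging over $b$ proves both inequalities.
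\end{proof}

\subsection{Tensorization}

\begin{proposition}\label{prop:approx}
Let $f\in L^\infty(Z)$ have both partial gradients. Then there are uniformly bounded finite tensors $F_n\to f$ in $L^2(Z)$ such that $|D_XF_n|$ and $|D_YF_n|$ $p$-converge to $|D_Xf|$ and $|D_Yf|$, respectively.
\end{proposition}
\begin{proof}
Choose a gauge for which $\varphi(|D_Xf|)$ and $\varphi(|D_Yf|)$ are integrable, and apply Subsection \ref{sub:interp} to $\E=\E_\varphi$. Put $a_j:=f_{A_j}$ and
\begin{equation}\label{eq:F}
F(x,y):=S(a(y))(x)=\sum_bU_b(x)\,\theta_b(a(y)).
\end{equation}
The functions $a_j$ are bounded, so the sum is finite. They are Sobolev by Lemma \ref{lem:average}. Hence $F$ is a finite tensor, and $|F|\le\|f\|_\infty+1$.

We first estimate the energy in $y$. On $\{y\mid a(y)\in\Delta\}$, the function $F(x,\cdot)$ differs from $\sum_jk_j^\Delta(x)a_j$ by a constant. By locality,
\[
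|D_YF|(x,y)\le\sum_jk_j^\Delta(x)\,|Da_j|(y)
\]
for a.e.\ $(x,y)$ with $a(y)\in\Delta$. Jensen's inequality, together with Lemmas \ref{lem:interp}(1) and \ref{lem:average}, gives for a.e.\ $y$
\begin{equation}\label{eq:Y}
\int_X\varphi(|D_YF|)\,dm_X\le\sum_jm_X(A_j)\,\varphi(|Da_j|)\le\int_X\varphi(|D_Yf|)\,dm_X .
\end{equation}

Next, put $\eta(y):=\delta+\|\widehat{a(y)}-f(\cdot,y)\|_2$. Lemma \ref{lem:interp}(2) with $u=f(\cdot,y)$ and the convexity of $\E_\varphi$ give
\begin{align}
\int_Z\varphi(|D_XF|)&\le\int_Z\varphi(|D_Xf|)+\lambda\int_Y\eta^2,\label{eq:X}\\
\int_Z|F-f|^2&\le\frac2\lambda\int_Z\varphi(|D_Xf|)+4\int_Y\eta^2.\label{eq:L2}
\end{align}
Take $\lambda=n$. By martingale convergence, we can then choose the partition and $\delta$ so that $\int_Y\eta^2\le n^{-2}$. Call the resulting tensor $F_n$. By \eqref{eq:L2}, $F_n\to f$ in $L^2$. By \eqref{eq:Y} and \eqref{eq:X}, Lemma \ref{lem:principle} applies in each variable.
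\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:lower} gives one implication and the inequality $\ge$. Conversely, let $f$ have both partial gradients, and put $g:=\|(|D_Xf|,|D_Yf|)\|_*$.

If $f$ is bounded, take $F_n$ from Proposition \ref{prop:approx}. By Proposition \ref{prop:tensor}, $|DF_n|$ is bounded by $\|(|D_XF_n|,|D_YF_n|)\|_*$, which $p$-converges to $g$. Lemma \ref{lem:closure} gives $f\in W^{1,p}(Z)$ and $|Df|\le g$.

In general, every truncation of $f$ has gradient at most $g$ by the bounded case. We apply Lemma \ref{lem:closure} once more.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} extends to complete separable metric spaces with measures that are finite on bounded sets. Multiply each measure by a bounded continuous weight, bounded away from zero on bounded sets, to obtain a probability measure. Since curves are bounded, this changes neither the exceptional families nor the minimal gradients. The pointwise formula then gives the required integrability for the original measures.
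\end{remark}

\section{Applications}\label{sec:appl}

\begin{proof}[Proof of Theorem \ref{thm:countable}]
For $Z_n=X_1\times\dots\times X_n$, the statement follows from Theorem \ref{thm:main} by induction. The space $Z$ is the $\ell_q$-product of $Z_n$ and the product of the remaining factors. So if $f\in W^{1,p}(Z)$, then $\|(|D_{X_i}f|)_{i\le n}\|_{q'}\le|Df|$ for all $n$.

Conversely, suppose that $g:=\|(|D_{X_i}f|)_i\|_{q'}\in L^p$. Let $E_n$ denote integration over the variables after the $n$-th. Lemma \ref{lem:average} gives $|D_{X_i}E_nf|\le E_n|D_{X_i}f|$ for $i\le n$. The finite case and Minkowski's inequality give $|DE_nf|\le E_ng$ on $Z_n$, and hence on $Z$. As $E_nf$ and $E_ng$ $p$-converge to $f$ and $g$, Lemma \ref{lem:closure} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bv}]
Denote the two integrals by $T_X$ and $T_Y$. For $u\in W^{1,1}(Z)$, Theorem \ref{thm:main} gives $|Du|=|D_Xu|+|D_Yu|$. Fatou's lemma then yields $\TV(f)\ge T_X+T_Y$.

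For the converse we may assume that $T_X+T_Y<\infty$ and, by truncation, that $f$ is bounded. Define $F$ by \eqref{eq:F}, now with $\E=\TV$. Since $\TV$ is convex and lower semicontinuous, $\sum_jm_X(A_j)\TV(a_j)\le T_Y$.

Choose uniformly bounded $W^{1,1}$-functions $a_j^l\to a_j$ and $U_b^l\to U_b$ in $L^1$, with $\int|Da_j^l|\to\TV(a_j)$ and $\int|DU_b^l|\to\TV(U_b)$. Only finitely many $b$ and $\Delta$ are involved. The tensors $F^l:=\sum_bU_b^l\,\theta_b(a^l)$ converge to $F$ in $L^1$. The corresponding derivatives $k_j^{\Delta,l}$ converge to $k_j^\Delta$ in $L^1$. Proposition \ref{prop:tensor} and locality give
\[
\int_Z|DF^l|\le\sum_b\int_Y\theta_b(a^l)\int_X|DU_b^l|+\sum_j\max_\Delta\|k_j^{\Delta,l}\|_1\int_Y|Da_j^l| .
\]
Letting $l\to\infty$ and using Lemma \ref{lem:interp}, we get $\TV(F)\le T_X+\lambda\int_Y\eta^2+T_Y$. Choose the parameters as in Proposition \ref{prop:approx}. Then $F\to f$ by Lemma \ref{lem:interp}(2), and lower semicontinuity finishes the proof.
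\end{proof}

\begin{example}\label{ex:norm}
Finite sums of products need not be dense in the norm $\|f\|_p+\||Df|\|_p$. Let $X=\prod_{i\ge1}[0,4^{-i}]$ with the $\ell_1$-distance and the product of the uniform measures, and let $Y=[0,1]$. The function
\[
f(x,y)=\sum_ix_ic_i(y),\qquad c_i(y)=\cos(2^{i+1}\pi y),
\]
is Lipschitz. By Theorem \ref{thm:countable}, the gradient of $f(\cdot,y)-f(\cdot,y')$ is the constant $\sup_i|c_i(y)-c_i(y')|$. This equals $2$ for almost every $(y,y')$, because doubling is ergodic on the two-dimensional torus.

If $f$ were a norm limit of finite sums of products, almost all $f(\cdot,y)$ would lie in a separable subspace of $W^{1,p}(X)$. Some set $B\subset Y$ of positive outer measure would then satisfy $\sup_i|c_i(y)-c_i(y')|\le1$ on $B\times B$. The same bound would hold on $\overline B\times\overline B$, a contradiction.
\end{example}

\section{Quotients of the Gaussian pyramid}\label{sec:quot}

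Here the relevant equality case is that of the Poincar\'e inequality. Passing from it to quadratic forms is the idea of Shioya and Yokota \cite{SY}, who applied it to the half-normal law. We apply it to a whole Gram matrix, and then recover the group from the Lipschitz condition.

Put $d=\dim W$ and $k=2d$. We regard $w\in W^k$ as a linear map $\R^k\to W$, with the Hilbert--Schmidt norm. Let $Q=W^k/H$, a pm-space whose closed balls are compact, and put $\Gr[w]:=w^{\mathsf T}w$. All Euclidean spaces carry the standard Gaussian measure. For a symmetric operator $A$ and $m\ge2$, the $m$-th cumulant of $\langle Ax,x\rangle$ is $2^{m-1}(m-1)!\tr A^m$.

\subsection{Gram matrices}
The first lemma is an equivariant form of a classical fact on quadratic forms with Wishart distribution.

\begin{lemma}\label{lem:wishart}
Let $E$ be an orthogonal $G$-module, and let $M$ be a $G$-invariant homogeneous quadratic map from $E$ to the symmetric $k\times k$ matrices. Suppose that $M$ has the same law as $\Gr$. Then $E=U^k\oplus E'$ as orthogonal $G$-modules, where $\dim U=d$ and $M(y,y')=y^{\mathsf T}y$.
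\end{lemma}
\begin{proof}
For symmetric $S$, write $\tr(SM(x))=\langle A(S)x,x\rangle$. Then $A(S)$ is symmetric, linear in $S$, and commutes with $G$. Comparing cumulants gives $\tr A(S)^m=d\tr S^m$ for $m\ge2$. Polarizing the cases $m=2,3$, we find
\[
\tr\big(A(S^2)-A(S)^2\big)^2=d\,(\tr S^4-2\tr S^4+\tr S^4)=0 .
\]
Hence $A(S)A(S')+A(S')A(S)=A(SS'+S'S)$.

Let $e_{il}$ be the matrix units. The operators $P_i=A(e_{ii})$ are projections onto mutually orthogonal submodules $U_i$ of dimension $d$. For $i\ne l$, the operator $B_{il}=A(e_{il}+e_{li})$ satisfies $B_{il}^2=P_i+P_l$ and $P_lB_{il}+B_{il}P_l=B_{il}$. So it exchanges $U_i$ and $U_l$ isometrically and vanishes on their orthogonal complement. For distinct $1,i,l$ we also have $B_{il}=B_{1i}B_{1l}+B_{1l}B_{1i}$. Identify each $U_i$ with $U:=U_1$ through $B_{1i}$. Then $B_{il}$ just exchanges two coordinates, and $M_{il}=\langle y_i,y_l\rangle$.
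\end{proof}

\begin{lemma}\label{lem:rigid}
Let $\dim U=d$, and let $T:U^k\to Q$ be $1$-Lipschitz with $\Gr T(y)=y^{\mathsf T}y$. Then $T(y)=[gy]$ for a fixed linear isometry $g:U\to W$.
\end{lemma}
\begin{proof}
If $y:\R^k\to U$ is onto, then $T(y)=[g_yy]$ for a linear isometry $g_y$, and the coset $Hg_y$ is unique. Suppose that $y'y^{\mathsf T}=\mathrm{id}_U$. For $o\in O(U)$ we have
\[
|y-oy'|^2=|y-y'|^2+2(d-\tr o).
\]
The Lipschitz condition gives $h\in H$ with $|g_yy-hg_{y'}y'|\le|y-y'|$. This forces $g_y^{-1}hg_{y'}=\mathrm{id}$, so $Hg_y=Hg_{y'}$.

If $(y,\bar y):\R^{2d}\to U\oplus U$ is invertible, there is $y'$ with $y'y^{\mathsf T}=y'\bar y^{\mathsf T}=\mathrm{id}_U$. Thus $Hg_y=Hg_{\bar y}$. Given two surjective maps, a generic $\bar y$ forms an invertible pair with each of them. So the coset is the same for all surjective $y$, and these are dense.
\end{proof}

\subsection{Recovering the group}

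\begin{proof}[Proof of Theorem \ref{thm:quot}]
Suppose that the homomorphism exists. By polar decomposition, the embedding $W\subset V^n$ can be taken isometric. Orthogonal projection then gives $W^l/H\prec V^{nl}/G$ for all $l$, which proves the inclusion.

Conversely, suppose that $Q\in P(G,V)$. Then $Q$ is a box limit of spaces dominated by some $V^{n_j}/G$. Box convergence provides maps to $Q$ which are almost isometric outside sets of small measure and almost preserve the measure (see \cite[Chapter 4]{S}). So there are $G$-invariant Borel maps $T_j:V^{n_j}\to Q$, invariant Borel sets $\Omega_j$ of measure tending to $1$, and $\epsilon_j\to0$, such that the law of $T_j$ converges to $m_Q$ and
\begin{equation}\label{eq:almost}
d_Q(T_jx,T_jx')\le|x-x'|+\epsilon_j\quad\text{for }x,x'\in\Omega_j .
\end{equation}

\emph{Step 1: quadratic forms.}
Fix a unit vector $c\in\R^k$. The function $r_c[w]:=|wc|$ is $1$-Lipschitz on $Q$, and $r_c^2$ has law $\chi_d^2$. Put
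\[
u_j(x):=\inf_{x'\in\Omega_j}\big(r_c(T_jx')+|x-x'|\big).
\]
This function is invariant, $1$-Lipschitz, and within $\epsilon_j$ of $r_c\circ T_j$ on $\Omega_j$. By Gaussian concentration, all its moments converge to those of $r_c$. Hence
\[
\operatorname{Var}(u_j^2)\to2d,\qquad\int|\nabla u_j^2|^2\le4\int u_j^2\to4d .
\]
Let $q_{j,m}$ be the Hermite component of $u_j^2$ of degree $m$. It is $G$-invariant, so $q_{j,1}=0$ because $V^G=0$. Therefore
\[
\sum_{m\ge3}(m-2)\|q_{j,m}\|_2^2=\int|\nabla u_j^2|^2-2\operatorname{Var}(u_j^2)\to0 .
\]

Write $q_{j,2}=\langle A_jx,x\rangle-\tr A_j$, where $A_j$ is symmetric and commutes with $G$. These polynomials converge in law to $\chi_d^2-d$. Their moments converge too, by hypercontractivity. Thus $\tr A_j^m\to d$ for $m=2,3,4$, and so $\tr(A_j^2-A_j)^2\to0$. Let $P_j(c)$ be the spectral projection of $A_j$ for $(1/2,\infty)$. Then $A_j-P_j(c)\to0$ in the Hilbert--Schmidt norm. Consequently $P_j(c)$ has rank $d$ for large $j$, and
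\[
r_c(T_jx)^2-|P_j(c)x|^2\to0\quad\text{in probability.}
\]

\emph{Step 2: a fixed summand.}
Let $c$ range over the vectors $e_i$ and $(e_i+e_l)/\sqrt2$, $i\ne l$. The corresponding functions $r_c^2$ determine $\Gr$ linearly. The ranges of the $P_j(c)$ span a submodule of $V^{n_j}$ of bounded dimension, and there are only finitely many isomorphism types of such submodules. Passing to a subsequence, we identify them isometrically with one module $E$, on which each $P_j(c)$ converges.

The limits define a quadratic map $M$ on $E$ with the law of $\Gr$. By Lemma \ref{lem:wishart}, we obtain splittings $V^{n_j}=U^k\oplus Z_j$ such that $\Gr T_j(y,z)-y^{\mathsf T}y\to0$ in probability. Shrinking $\Omega_j$ and enlarging $\epsilon_j\to0$, we may assume that $\Omega_j$ is still invariant, has measure at least $1-\epsilon_j^2$, and
\begin{equation}\label{eq:gram}
|\Gr T_j(y,z)-y^{\mathsf T}y|\le\epsilon_j\quad\text{on }\Omega_j .
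\end{equation}

\emph{Step 3: limits of slices.}
Let $Z_j'$ be the set of $z$ for which the slice $\{y\mid(y,z)\in\Omega_j\}$ has measure at least $1-\epsilon_j$. It is invariant and has measure at least $1-\epsilon_j$. Every fixed ball in $U^k$ meets all these slices when $j$ is large.

Take any $z_j\in Z'_j$. By \eqref{eq:almost}, \eqref{eq:gram} and a diagonal argument, there are a subsequence and a map $T$ such that $T_j(y_j,z_j)\to T(y)$ whenever $y_j\to y$ and $(y_j,z_j)\in\Omega_j$. The map $T$ satisfies the assumptions of Lemma \ref{lem:rigid}, so $T(y)=[gy]$. We call $Hg$ the \emph{limit coset} of $(z_j)$.

If $(z_j)$ and $(z'_j)$ have limit cosets $Hg$ and $Hg'$ and $|z_j-z_j'|$ is bounded, then $Hg=Hg'$. Indeed, $d_Q([gy],[g'y])$ is bounded in $y$ by \eqref{eq:almost}, and it is homogeneous, so it vanishes. Moreover, for $\sigma\in G$, the invariance of $T_j$ shows that $(\sigma z'_j)$ has limit coset $Hg'\sigma^{-1}$.

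\emph{Step 4: an invariant coset.}
Fix a surjective $y_0\in U^k$. For $z\in Z_j'$, choose $y_j(z)$ in the slice so that $y_j(z)\to y_0$ uniformly in $z$. The points $\tau_j(z):=T_j(y_j(z),z)$ lie in a fixed compact subset of $Q$. By a finite covering argument, there is $\xi\in Q$ with the following property. For every $r>0$, the closures of the sets
\[
B_j:=\{z\in Z_j'\mid d_Q(\tau_j(z),\xi)<r\}
\]
have measure bounded away from zero along a subsequence.

Fix $\sigma\in G$ and $r>0$. By Gaussian concentration, the distance between $B_j$ and $\sigma B_j$ is bounded along this subsequence. Choose $z_j,z_j'\in B_j$ with $|z_j-\sigma z_j'|$ bounded. Step 3 gives isometries $g,g'$ such that $Hg=Hg'\sigma^{-1}$ and both $[gy_0]$ and $[g'y_0]$ are within $r$ of $\xi$.

Let $r\to0$ and use compactness of the set of isometries. Since $y_0$ is onto, there is only one coset $Hg_0$ with $[g_0y_0]=\xi$. We obtain $Hg_0=Hg_0\sigma^{-1}$ for every $\sigma\in G$. Thus $\sigma\mapsto g_0\,\sigma|_U\,g_0^{-1}$ is a continuous homomorphism into $H$. It makes $W$ isomorphic to the submodule $U$ of $V^{n_j}$.
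\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quot}]
(1) By \cite{EKM}, the Poincar\'e constant $C_{2,2}$ extends to a $1$-homogeneous invariant of pyramids, and $C_{2,2}(P(G,V))=\lim_nC_{2,2}(V^n/G)$. Invariant functions have no Hermite component of degree one, so $C_{2,2}(V^n/G)\le1/\sqrt2$. Truncations of $|x|^2$ give equality. Both pyramids therefore have constant $1/\sqrt2$, and $t=1$.

(2) Suppose that the pyramids coincide. By Theorem \ref{thm:quot} and irreducibility, each of $\dim V$ and $\dim W$ divides the other. So the dimensions agree, and each group is conjugate by an isometry to a subgroup of the other. These compact Lie groups then have the same dimension and the same number of components. Hence the inclusions are equalities. The converse is immediate.

(3) Let $G=\prod_iO(d_i)$ and $H=\prod_lO(d'_l)$. A homomorphism as in Theorem \ref{thm:quot} amounts to making each $\R^{d'_l}$ a direct sum of copies of the $G$-modules $\R^{d_i}$. This is possible exactly when every $d'_l$ lies in the semigroup generated by the $d_i$.
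\end{proof}

\end{document}
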